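\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{falseconj}[thm]{False Claim}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\on{\operatorname}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\FF{\mathbb{F}}
\newcommand\LL{\mathbb{L}}
\newcommand\PP{\mathbb{P}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\mcl{\mathcal}
\newcommand\Sym{\on{Sym}}
\newcommand\Var{\on{Var}}
\newcommand\Br{\on{Br}}
\newcommand\Sec{\on{Sec}}
\newcommand\an{\mathrm{an}}
\newcommand\nm[1]{\langle #1\rangle}

\begin{document}

\title{When Symmetric Powers Stabilize}
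\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vakil and Wood conjectured that the normalized classes of the symmetric powers of a variety converge in the completed Grothendieck ring. Litt showed that this fails for surfaces with $p_g>0$ under either of two hypotheses, both since disproved. We show unconditionally that it fails for every smooth projective complex variety with a non-zero holomorphic form of positive even degree, for very general non-Fano hypersurfaces of dimension at least two, and for some Enriques surfaces. On the other hand, it holds for every Dolgachev surface, although the symmetric powers of such a surface are pairwise not stably birational. We deduce that, for a regular surface not of general type, the conjecture holds throughout the deformation class if and only if $p_g=0$ and $H_1(X,\ZZ)=0$.
\end{abstract}

\maketitle

\section{Introduction}
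Write $K_0(\Var_k)$ for the Grothendieck ring of varieties over a field $k$, and $\LL$ for the class of the affine line. Inverting $\LL$ and completing with respect to dimension gives a ring $\hat K$, recalled in Section 2. Vakil and Wood \cite[Conjecture 1.25]{VW} conjectured that
$$\lim_{n\to\infty}\frac{[\Sym^nX]}{\LL^{n\dim X}}$$
exists in $\hat K$ for every geometrically irreducible $X$. Following them, we call this property of $X$ \emph{motivic stabilization of symmetric powers}, or MSSP.

Litt \cite{Litt} proved that if $X$ is a smooth projective complex surface with $p_g>0$, then the $\Sym^nX$ do not stabilize up to stable birational equivalence, nor in $K_0(\Var_\CC)/\LL$. He deduced that MSSP fails for $X$, provided that either the cut-and-paste conjecture holds or $\LL$ is not a zero divisor. Borisov \cite{Borisov} later disproved both hypotheses. The statement modulo $\LL$ has been extended by Wood to all surfaces of non-negative Kodaira dimension \cite[Section 5]{Litt}, by Shein \cite{Shein} to varieties of dimension at least two with a non-zero plurigenus or a non-zero form of positive even degree, and by Ershov \cite{Ershov} to certain unirational and Fano varieties. To carry these results over to $\hat K$ one would have to cancel a power of $\LL$, and we know of no unconditional counterexample to MSSP in the literature.

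Here we work in $\hat K$ itself. We first remove the hypotheses from Litt's result and extend it to all dimensions: MSSP fails whenever $X$ has a non-zero holomorphic form of positive even degree (Theorem \ref{formsthm}). This step is elementary. We then give a second obstruction, which comes from applying the Dold-Thom theorem to the dual complex of a degeneration (Theorem \ref{dualthm}). It yields counterexamples with no such forms, including very general quintic threefolds and some Enriques surfaces.

One would now expect MSSP to fail for every surface of non-negative Kodaira dimension, as stabilization modulo $\LL$ does. Most of the paper is devoted to showing that it does not: \emph{MSSP holds for every Dolgachev surface} (Theorem \ref{dolgthm}). The reason is a relation among genus one curves of coprime periods which appears only after inverting $\LL$ (Theorem \ref{torsorthm}). Together with the two obstructions, this determines exactly which deformation classes of regular surfaces, not of general type, satisfy MSSP (Theorem \ref{mainthm}). Sections 5 and 6 do not use Section 4 until the proof of that theorem.

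\subsection{Attributions}
Holomorphic forms were first used as a motivic measure by Larsen and Lunts \cite{LL}, and the use of Bittner's presentation to produce invariants of $\hat K$ goes back to Ekedahl \cite{Ekedahl}. Skeleta of symmetric powers of degenerations were studied by Brown and Mazzon \cite{BM}. Lemma \ref{latticelem} rests on R\"okaeus' formula for the class of a quasi-split torus \cite{Rokaeus}. The device in Lemmas \ref{latticelem} and \ref{coprimelem}, which combines twisted tori with isogenies of permutation lattices at two different primes, also occurs in an argument of Ganz, recalled in \cite[Section 2]{Torsion}; we prove the form we need. The secant geometry in Proposition \ref{secantprop} is classical. It is a first-order version of Thaddeus' flips \cite{Thaddeus}, and its use here was suggested by the motivic Siegel formula \cite{BD}. A related Cremona transformation was used for elliptic quintics by Shinder and Zhang \cite{SZ}.

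\section{A False Claim and the Main Results}
All fields below contain $\CC$, except for coefficient fields. Put $\mcl M_k=K_0(\Var_k)[\LL^{-1}]$, and let $F^i\subset\mcl M_k$ be the subgroup generated by the classes $[Y]\LL^{-r}$ with $\dim Y-r\le i$. Set
$$\hat K_k=\varprojlim_{i\to-\infty}\mcl M_k/F^i,$$
and write $F^i$ also for the induced filtration of $\hat K_k$. For irreducible $Y$ put
$$\nm{Y}=[Y]\,\LL^{-\dim Y}\in F^0.$$
The class of $\nm Y$ modulo $F^{-1}$ is a stable birational invariant. In particular, if $Y$ is rational then $\nm Y\in1+F^{-1}$, so $[Y]$ is a unit in $\hat K_k$.

\begin{conj}[Vakil, Wood; MSSP {\cite[Conjecture 1.25]{VW}}]
If $X$ is quasi-projective and geometrically irreducible, then the sequence $\nm{\Sym^nX}$ converges in $\hat K_k$.
\end{conj}

\begin{thm}[Unconditional failure of MSSP]\label{formsthm}
Let $X$ be a smooth connected projective complex variety with $H^0(X,\Omega_X^{2i})\ne0$ for some $i>0$. Then MSSP fails for $X$.
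\end{thm}

Thus Litt's Hodge-theoretic heuristic \cite[Section 5]{Litt} does give an obstruction in $\hat K$. It is not the only one, as the odd-dimensional cases of the next result show.

\begin{thm}[Hypersurfaces]\label{hyperthm}
MSSP fails for a very general complex hypersurface of dimension $d\ge2$ and degree at least $d+2$.
\end{thm}

These theorems, and Wood's result modulo $\LL$, suggest the following.

\begin{falseconj}\label{falseclaim}
A smooth projective complex surface satisfies MSSP if and only if it has Kodaira dimension $-\infty$.
\end{falseconj}

Recall that a \emph{Dolgachev surface} is a relatively minimal elliptic surface over $\PP^1$ with $p_g=q=0$ and exactly two multiple fibers, of coprime multiplicities. It is simply connected and has Kodaira dimension $1$.

\begin{thm}[Stabilization for Dolgachev surfaces]\label{dolgthm}
Let $X\to\PP^1$ be a relatively minimal complex elliptic surface with $p_g=q=0$ whose multiple fibers have pairwise coprime multiplicities. Then $\nm X\equiv1\bmod F^{-1}$, and MSSP holds for $X$.
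\end{thm}

So False Claim \ref{falseclaim} is indeed false. By Wood's result, the symmetric powers of a Dolgachev surface are pairwise not stably birational and do not stabilize modulo $\LL$. Hence the two notions of stabilization compared in \cite{Litt}, which agreed in all the examples known there, are different. For regular surfaces not of general type, the correct criterion is topological.

\begin{thm}[Classification]\label{mainthm}
Let $X$ be a smooth connected projective complex surface with $q=0$ which is not of general type. The following are equivalent.
\begin{enumerate}
\item[(i)] MSSP holds for every projective surface deformation equivalent to $X$.
\item[(ii)] $p_g(X)=0$ and $H_1(X,\ZZ)=0$.
\end{enumerate}
\end{thm}

Section 3 collects general facts about $\hat K$. Section 4 contains the two obstructions. In Section 5 we prove a relation among Severi-Brauer varieties. In Section 6 we transfer it to genus one curves, prove Theorems \ref{dolgthm} and \ref{mainthm}, and list the cases that we cannot decide.

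\section{Preliminaries}
\begin{lem}[Spreading out]\label{spreadlem}
Let $S$ be a $k$-variety and $x\in K_0(\Var_S)$. Suppose that for every point $s\in S$, the fiber $x_s$ lies in $F^{i-\dim\overline{\{s\}}}\mcl M_{k(s)}$. Then the image of $x$ in $\mcl M_k$ lies in $F^i$. In particular, if every $x_s$ vanishes in $\hat K_{k(s)}$, then $x$ vanishes in $\hat K_k$.
\end{lem}
\begin{proof}
Let $s$ be a generic point of $S$. After clearing powers of $\LL$, the hypothesis at $s$ is an identity in $K_0(\Var_{k(s)})$. This ring is the colimit of the $K_0(\Var_U)$ over the open neighborhoods $U$ of $s$, so the identity holds over some $U$. For $U$ small, spreading a $k(s)$-variety out over $U$ raises its dimension by $\dim U$. Hence $x|_U$ has image in $F^i$. Conclude by Noetherian induction.
\end{proof}

The motivic zeta function $Z_{[Y]}(t)=\sum_n[\Sym^nY]t^n$ takes sums to products, and satisfies $Z_{\LL[Y]}(t)=Z_{[Y]}(\LL t)$ \cite[Lemma 4.4]{Gottsche}. It therefore extends to a group homomorphism
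$$\mcl M_k\to1+t\mcl M_k[[t]],\qquad x\mapsto Z_x(t)=1+xt+\cdots.$$
If $x\in F^i$, then the coefficient of $t^n$ in $Z_x(t)$ lies in $F^{ni}$, as one checks on generators.

\begin{lem}\label{zetalem}
\begin{enumerate}
\item[(a)] Whether MSSP holds for $X$ depends only on $\nm X$ modulo $F^{-1}$. In particular MSSP is a birational invariant, and it holds if $\nm X\equiv1\bmod F^{-1}$.
\item[(b)] An idempotent $e\in F^0\hat K_k$ which is killed by a positive integer is zero.
\end{enumerate}
\end{lem}
\begin{proof}
(a) MSSP says that the coefficients of $(1-t)Z_{\nm X}(t)$ tend to zero. The power series over $F^0$ whose coefficients tend to zero form a ring, and $Z_z(t)$ is a unit of this ring for every $z\in F^{-1}$.

(b) Let $B=F^0/F^{-1}$. The zeta function induces a homomorphism $B\to1+tB[[t]]$. If the image of $e$ in $B$ is non-zero, then some homomorphism from $B$ to a field $\kappa$ sends it to $1$. The image of $Z_e(t)$ is then a root of unity in $\kappa[[t]]$ of the form $1+t+\cdots$. This is impossible, since $\kappa$ is algebraically closed in $\kappa((t))$. So $e\in F^{-1}$, and $e=e^j\in F^{-j}$ for all $j\ge1$.
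\end{proof}

\begin{thm}[Bittner {\cite[Theorem 3.1, Corollary 3.4]{Bittner}}]\label{bittnerthm}
Let $k$ be algebraically closed. The group $K_0(\Var_k)$ is generated by the smooth projective varieties, subject to $[\emptyset]=0$ and the relations $[\on{Bl}_ZY]-[E]=[Y]-[Z]$, where $Z\subset Y$ is smooth and closed and $E$ is the exceptional divisor. There is a ring involution $\mathbb D$ of $\mcl M_k$ with $\mathbb D(\LL)=\LL^{-1}$ and $\mathbb D([Y])=\nm Y$ for $Y$ smooth, connected and projective.
\end{thm}

\begin{cor}\label{dualcor}
Let $X$ be an irreducible variety over an algebraically closed field $k$, and let $Y_n$ be a smooth projective variety birational to $\Sym^nX$. If MSSP holds for $X$, then there is an $m$ such that for each $n\ge m$ we have
\begin{equation}\label{Lrelation}
\LL^N([Y_n]-[Y_m])\in\LL^{N+1}K_0(\Var_k)\quad\text{for some }N\geq 0.
\end{equation}
\end{cor}
\begin{proof}
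Choose $m$ so that $\nm{Y_n}-\nm{Y_m}\in F^{-1}$ for all $n\ge m$. By resolution of singularities, $F^{-1}$ is generated by the classes $\nm Z\LL^{-r}$ with $Z$ smooth, connected and projective and $r\ge1$. Apply $\mathbb D$ and clear denominators.
\end{proof}

\section{Holomorphic Forms and Dual Complexes}
By Corollary \ref{dualcor}, we need stable birational invariants for which the factor $\LL^N$ can be cancelled. This is possible when the invariant is the constant term of a polynomial invariant on which $\LL$ acts as multiplication by the variable.

\begin{proof}[Proof of Theorem \ref{formsthm}]
The Hodge-Deligne polynomial is a ring homomorphism $K_0(\Var_\CC)\to\ZZ[u,v]$ sending $\LL$ to $uv$. Suppose that MSSP holds. Apply this homomorphism to (\ref{Lrelation}), cancel $(uv)^N$, and set $v=0$. We get $h^{j,0}(Y_n)=h^{j,0}(Y_m)$ for all $j$ and all $n\ge m$.

Let $\omega$ be a non-zero holomorphic $2i$-form on $X$. Since its degree is even, the non-zero form $\on{pr}_1^*\omega\wedge\dots\wedge\on{pr}_n^*\omega$ on $X^n$ is $S_n$-invariant. Its trace along $X^n\dashrightarrow Y_n$ is therefore a non-zero holomorphic form of degree $2in$. Taking $2in>\dim Y_m$ gives a contradiction.
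\end{proof}

The second obstruction uses weight complexes. Fix a prime $p$. Let $\mcl Y$ be a smooth quasi-projective complex variety, with a smooth projective compactification $D^{(0)}$ whose boundary $D$ has simple normal crossings. Let $D^{(i)}$ be the disjoint union of the $i$-fold intersections of components of $D$. Let $w_{j,i}(\mcl Y)$ be the dimension of the homology at $D^{(i)}$ of the complex
\begin{equation}\label{weightcomplex}
\cdots\to H_{2j}(D^{(2)},\FF_p)\to H_{2j}(D^{(1)},\FF_p)\to H_{2j}(D^{(0)},\FF_p),
\end{equation}
and put $w_i(\mcl Y)=\sum_jw_{j,i}(\mcl Y)u^j$. For $i\ge1$, the constant term of $w_{i+1}(\mcl Y)$ is the dimension of the $i$-th mod $p$ homology group of the dual complex of $D$.

\begin{thm}[Gillet-Soul\'e, Voevodsky, Bondarko]\label{weightthm}
The polynomials $w_i(\mcl Y)$ do not depend on the compactification. If $\mcl E$ is a vector bundle of rank $r$ on $\mcl Y$, and $\mcl Z\subset\mcl Y$ is smooth and closed of codimension $c$, then
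$$w_i(\PP\mcl E)=(1+u+\dots+u^{r-1})\,w_i(\mcl Y),\qquad w_i(\on{Bl}_{\mcl Z}\mcl Y)=w_i(\mcl Y)+(u+\dots+u^{c-1})\,w_i(\mcl Z).$$
\end{thm}

Indeed, (\ref{weightcomplex}) is obtained by applying $H_{2j}(-,\FF_p)$ to the weight complex of $\mcl Y$ \cite[Section 2]{GS}. That complex is the value of an exact functor on the integral motive with compact support $M^c(\mcl Y)$ \cite[Propositions 6.3.1, 6.6.2]{Bondarko}. The two formulas come from direct sum decompositions of motives \cite[Propositions 3.5.1, 3.5.3]{Voevodsky}, which pass to $M^c$ by duality \cite[Theorem 4.3.7]{Voevodsky}.

Let $\Omega$ be the algebraic closure of $\CC(t)$ in the field of Puiseux series. As an abstract field $\Omega\simeq\CC$, so a counterexample to MSSP over $\Omega$ gives one over $\CC$. For a finite extension $k\subset\Omega$ of $\CC(t)$, let $k_t$ be its $t$-adic completion. For a $k$-variety $Y$, let $Y^{\an}$ be the Berkovich space of $Y_{k_t}$.

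\begin{prop}\label{berkprop}
Let $Y,Y'$ be smooth connected projective $\Omega$-varieties with $\LL^N([Y]-[Y'])\in\LL^{N+1}K_0(\Var_\Omega)$. Then, over every sufficiently large finite field of definition $k$, we have $H_i(Y^{\an},\FF_p)=0$ for $i>\dim Y'$.
\end{prop}
\begin{proof}
Substituting $\LL=[\PP^1]-1$ turns the hypothesis into a linear relation among smooth projective varieties. By Theorem \ref{bittnerthm}, it is a consequence of finitely many blow-up relations. For $k$ large, all the varieties and blow-ups involved spread out to smooth projective families over an affine curve $U$ with function field $k$. Let $\overline U$ be the smooth completion of $U$. We may assume that the point $b\in\overline U$ given by the $t$-adic valuation is not in $U$.

Apply $w_{i+1}$ to the total spaces of these families. By Theorem \ref{weightthm} it respects the blow-up relations, and taking the product with $\PP^1$ multiplies it by $1+u$. So the total spaces $\mcl Y,\mcl Y'$ of the families of $Y,Y'$ satisfy
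$$u^N\big(w_{i+1}(\mcl Y)-w_{i+1}(\mcl Y')\big)\in u^{N+1}\ZZ[u].$$
Hence the boundary dual complexes of $\mcl Y$ and $\mcl Y'$ have the same $i$-th mod $p$ Betti number for $i\geq 1$. That of $\mcl Y'$ has dimension at most $\dim Y'$.

Now choose the compactification of $\mcl Y$ to map to $\overline U$. Its boundary dual complex is the disjoint union of the dual complexes of the fibers over $\overline U\setminus U$. The dual complex of the fiber over $b$ is a deformation retract of $Y^{\an}$ \cite[Theorem 3.1.3]{NX}.
\end{proof}

\begin{thm}[The Dold-Thom obstruction]\label{dualthm}
Let $k\subset\Omega$ be finite over $\CC(t)$, and let a finite group $G$ act on smooth projective geometrically connected $k$-varieties $V_1,\dots,V_r$. Suppose that each $V_j$ has a projective strictly semistable model over the valuation ring of $k_t$ to which the action extends. Let $\Delta$ be the product of the dual complexes of the special fibers. If $H_1(\Delta/G,\ZZ)$ has non-zero torsion, or if $H_i(\Delta/G,\ZZ)\ne0$ for some $i\ge2$, then MSSP fails for
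$$X=(V_1\times\dots\times V_r)_\Omega/G.$$
\end{thm}
\begin{proof}
Put $V=\prod V_j$ and $G_n=G^n\rtimes S_n$. Let $Y_n\to V^n/G_n$ be a projective resolution over $k$, so that $(Y_n)_\Omega$ is a smooth model of $\Sym^nX$.

We claim that $\Sym^n(\Delta/G)$ is a retract of $Y_n^{\an}$, and remains so after any finite extension of $k$. The fiber product of the given models is a polystable model of $V^n$ with an action of $G_n$. By \cite[Theorems 5.2, 5.4]{Berkovich}, its skeleton is $\Delta^n$, and there is a $G_n$-equivariant retraction $(V^n)^{\an}\to\Delta^n$. This gives a map
$$Y_n^{\an}\to(V^n)^{\an}/G_n\to\Delta^n/G_n=\Sym^n(\Delta/G).$$
The points of the skeleton are monomial valuations on the function field of $V^n$. So the invariant rational map $V^n\dashrightarrow Y_n$ is defined at all of them, and it induces a continuous section $\Delta^n/G_n\to Y_n^{\an}$. Extending $k$ preserves polystability and does not change the skeleton, so the claim follows.

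By the Dold-Thom theorem \cite{DT}, $\varinjlim\Sym^n(\Delta/G)$ is weakly equivalent to $\prod_{i\ge1}K(H_i(\Delta/G,\ZZ),i)$. By hypothesis this product has a factor $K(\ZZ,i)$ with $i\ge2$, or a factor $K(\ZZ/p^a,i)$ with $a,i\ge1$. In the first case take any prime $p$. In both cases the factor has non-zero mod $p$ homology in arbitrarily high degrees \cite{Cartan}.

Suppose that MSSP holds, and let $m$ be as in Corollary \ref{dualcor}. There are then $i>\dim Y_m$ and $n\ge m$ with $H_i(\Sym^n(\Delta/G),\FF_p)\ne0$. By the claim, $H_i(Y_n^{\an},\FF_p)\ne0$ over every finite extension of $k$. This contradicts Proposition \ref{berkprop}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyperthm}]
Let $\delta\ge d+2$. Let $l_1,\dots,l_\delta$ be linear forms on $\PP^{d+1}$ with rational coefficients, in general position. Let $f$ be a form of degree $\delta$ whose coefficients are algebraically independent over $\QQ$. Consider the family $tf+l_1\cdots l_\delta=0$. Along the special fiber, its singularities have local equations $tz=x_1\cdots x_r$. Blowing up the components of the special fiber in turn gives the usual small resolution. This is strictly semistable, and its dual complex is the $d$-skeleton of a $(\delta-1)$-simplex, which has $H_d\ne0$. So MSSP fails for the geometric generic fiber, by Theorem \ref{dualthm}.

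The coefficients of that fiber are algebraically independent over $\QQ$. Any complex hypersurface of degree $\delta$ with algebraically independent coefficients is therefore obtained from it by some isomorphism $\Omega\simeq\CC$.
\end{proof}

\begin{cor}[Elliptic surfaces with torsion]\label{torsioncor}
Let $m_1,\dots,m_r\ge2$ be integers such that some prime $p$ divides both $m_1$ and $m_2$. Then MSSP fails for some relatively minimal complex elliptic surface over $\PP^1$ with Euler number $12$ and multiple fibers of multiplicities $m_1,\dots,m_r$. In particular, taking $(m_1,m_2)=(2,2)$ and $r=2$, it fails for some Enriques surface.
\end{cor}
\begin{proof}
Let $E/\Omega$ be the elliptic curve with $j$-invariant $1/t$. Take $k$ large enough for what follows. Over $k_t$ we have $E=\Gm/q^{\ZZ}$, and the minimal regular model of $E$ is strictly semistable, with dual complex the circle $\mathbb R/\ZZ$. Translation by $x\in\Gm$ rotates this circle by $\on{ord}(x)/\on{ord}(q)$, and inversion reflects it.

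Let $\zeta_m$ be a primitive $m$-th root of unity. Let $\tau_1,\dots,\tau_r$ be the translations by
$$\zeta_{m_1}q^{1/p},\quad\zeta_{m_2}q^{-1/p},\quad\zeta_{m_3},\ \dots,\ \zeta_{m_r}.$$
They have orders $m_1,\dots,m_r$. In the product of $\ZZ/p$ with the automorphism group of the curve $E$, put
$$g_1=(1,\tau_1),\quad g_2=(-1,\tau_2),\quad g_j=(0,\tau_j)\ \ (3\le j\le r),\quad g_{r+1}=(0,[-1]),\quad g_{r+2}=(g_1\cdots g_{r+1})^{-1}.$$
These generate a finite group $G$ acting on $E$. Let $\chi:G\to\ZZ/p$ be the first projection. The element $g_{r+2}$ lies in $\ker\chi$ and acts on $E$ by an involution $x\mapsto c-x$.

Let $\PP^1$, marked at $0$, $t$ and $r$ distinct non-zero constants, degenerate to a union of two lines, with the first two points on one of the lines. The connected admissible $G$-cover of this nodal curve with local monodromies $g_1,\dots,g_{r+2}$ deforms to a $G$-cover $C\to\PP^1$ of the generic fiber \cite{ACV}. Resolving the nodes of the total space gives an equivariant strictly semistable model of $C$. Its dual graph $\Gamma$ has an interval as its quotient. The stabilizer of each point of $\Gamma$ is conjugate to a subgroup of
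$$G'=\nm{g_1,g_2}\quad\text{or}\quad G''=\nm{g_3,\dots,g_{r+2}}.$$

Put $\Delta=\Gamma\times\mathbb R/\ZZ$. We have $G''\subset\ker\chi$, and each $g\in G'$ rotates the circle by $\chi(g)/p$. Hence all stabilizers of points of $\Delta$ lie in $\ker\chi$, and $\Delta/\ker\chi\to\Delta/G$ is a connected unramified $\ZZ/p$-cover. On the other hand,
$$H^1(\Delta/G,\QQ)=H^1(\Gamma,\QQ)^G\oplus H^1(\mathbb R/\ZZ,\QQ)^G=0.$$
So $H_1(\Delta/G,\ZZ)$ is finite and non-zero. By Theorem \ref{dualthm}, MSSP fails for $(C\times E)/G$.

Finally, consider the relatively minimal model of $(C\times E)/G\to\PP^1$. Over the first $r$ branch points it has fibers of multiplicities $m_1,\dots,m_r$ with smooth reduction. Over the last two it has fibers of type $I_0^*$. All other fibers are smooth, so the Euler number is $12$.
\end{proof}

\section{Tori and Severi-Brauer Varieties}
We turn to the construction of relations in $\hat K$. Let a finite group $G$ act freely on a quasi-projective $k$-variety $V$. For a finite $G$-set $S$, write $V_S=(V\times S)/G$.

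\begin{lem}\label{latticelem}
If $\ZZ[S]\simeq\ZZ[S']$ as $G$-modules, then $[V_S]=[V_{S'}]$ in $\hat K_k$.
\end{lem}
\begin{proof}
Let $B(G)$ be the Burnside ring, and let $\varphi:B(G)[\LL]\to\mcl M_k$ be the $\ZZ[\LL]$-linear map sending $[S]$ to $[V_S]$. Define $\theta_G(S)\in B(G)[\LL]$, for all $G$ at once, by the recursion
$$\LL^{|S|}=\sum_{R}\on{Ind}_{G_R}^G\theta_{G_R}(R).$$
Here $R$ runs over representatives of the $G$-orbits of subsets of $S$, and $G_R$ is the stabilizer of $R$. The quotient $(V\times\mathbb A^S)/G$ is a vector bundle over $V/G$, and it is stratified by the varieties $(V\times\Gm^R)/G_R$. By induction,
$$\varphi(\theta_G(S))=[(V\times\Gm^S)/G].$$

For a subgroup $H$, counting $H$-fixed points is a ring homomorphism $B(G)\to\ZZ$, and these homomorphisms are jointly injective. By the recursion, this homomorphism sends $\theta_G(S)$ to $\prod_O(\LL^{|O|}-1)$, where $O$ runs over the $H$-orbits in $S$. It sends $\sum_i[\Sym^iS]z^i$ to $\prod_O(1-z^{|O|})^{-1}$. We obtain R\"okaeus' formula
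\begin{equation}\label{rokaeus}
\theta_G(S)=\LL^{|S|}\Big(\sum_{i\ge0}[\Sym^iS]\,\LL^{-i}\Big)^{-1}\quad\text{in }B(G)((\LL^{-1})).
\end{equation}

The differences $[S]-[S']$ with $\ZZ[S]\simeq\ZZ[S']$ form an ideal $\mathfrak a\subset B(G)$. Take such a pair, with $|S|=|S'|=n$. Since $\ZZ[\Sym^iS]=\Sym^i\ZZ[S]$, we have $[\Sym^iS]-[\Sym^iS']\in\mathfrak a$ for all $i$. So (\ref{rokaeus}) gives
$$\theta_G(S)-\theta_G(S')=-([S]-[S'])\LL^{n-1}+\sum_{i=2}^na_i\LL^{n-i},\qquad a_i\in\mathfrak a.$$
The tori $\Gm^S$ and $\Gm^{S'}$ are equivariantly isomorphic, so $\varphi$ kills the left side. Hence $\varphi(\mathfrak a)\subset\sum_{i\ge1}\LL^{-i}\varphi(\mathfrak a)$. As $\varphi(\mathfrak a)\subset F^{\dim V}$, iterating shows that $\varphi(\mathfrak a)\subset F^j$ for every $j$.
\end{proof}

\begin{defn}[Isogenous covers]
Two $k$-varieties $Y,Y'$ are \emph{$m$-isogenous} if there are finite \'etale maps $f:Y\to Z$ and $f':Y'\to Z$ to a smooth geometrically connected quasi-projective variety such that $f_*\ZZ[1/m]\simeq f'_*\ZZ[1/m]$ as \'etale sheaves.
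\end{defn}

\begin{lem}\label{coprimelem}
Suppose that $Y_j$ and $Y_j'$ are $m_j$-isogenous for $j=1,2$, with $m_1$ and $m_2$ coprime. Then
$$([Y_1]-[Y_1'])([Y_2]-[Y_2'])=0\quad\text{in }\hat K_k.$$
\end{lem}
\begin{proof}
Passing to Galois covers of the bases, write $Y_j=(V_j)_{S_j}$ and $Y_j'=(V_j)_{S_j'}$ for free actions of finite groups $G_j$. There are $G_j$-maps $\ZZ[S_j]\rightleftarrows\ZZ[S_j']$ whose two composites are multiplication by a power of $m_j$. That power of $m_j$ is thus null-homotopic on the complex $\ZZ[S_j]\to\ZZ[S_j']$. Since $m_1$ and $m_2$ are coprime, the identity is null-homotopic on the tensor product of the two complexes. In other words,
$$0\to\ZZ[S_1\times S_2]\to\ZZ[S_1'\times S_2]\oplus\ZZ[S_1\times S_2']\to\ZZ[S_1'\times S_2']\to0$$
is a split exact sequence of $G_1\times G_2$-modules. Apply Lemma \ref{latticelem} to $V_1\times V_2$.
\end{proof}

Now let $A$ be an \'etale $k$-algebra of degree $1$ or $2$, and write $R$ for Weil restriction from $A$ to $k$. Given $\alpha\in\Br(A)$, choose a Severi-Brauer $A$-scheme $P_\alpha$ with class $\alpha$, of constant relative dimension $n-1$. As $R\PP^{n-1}$ is rational, we may put
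$$y_\alpha=[RP_\alpha]/[R\PP^{n-1}]\in F^0\hat K_k.$$
Say that a field $k'\supset k$ \emph{splits} $\alpha$ if $\alpha$ vanishes in $\Br(A\otimes_kk')$. Lemma \ref{spreadlem} gives
\begin{equation}\label{absorb}
y_\alpha[Q]=[Q]\quad\text{if every residue field of the $k$-variety $Q$ splits }\alpha.
\end{equation}
This applies to $Q=RP_\alpha$, for any choice of $P_\alpha$. So $y_\alpha$ is an idempotent which depends only on $\alpha$. Taking $Q=RP_\alpha\times RP_\beta$ gives $y_\alpha y_\beta y_{\alpha+\beta}=y_\alpha y_\beta$. Therefore
\begin{equation}\label{ideal}
1-y_{\alpha+\beta}\text{ lies in the ideal generated by }1-y_\alpha\text{ and }1-y_\beta.
\end{equation}
If $\alpha$ and $\beta$ have coprime orders, then both are multiples of $\alpha+\beta$, and (\ref{absorb}) also gives $y_{\alpha+\beta}=y_\alpha y_\beta$.

\begin{prop}[Coprime Brauer classes]\label{brauerprop}
If $\alpha,\beta\in\Br(A)$ have coprime orders, then $y_{\alpha+\beta}+1=y_\alpha+y_\beta$.
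\end{prop}

We must show that the idempotent $e=(1-y_\alpha)(1-y_\beta)$ vanishes. We will use Lemma \ref{coprimelem} to show that it is torsion.

\begin{proof}
We treat algebras of degree $1$ first and then those of degree $2$, each time over all fields $k$ at once. If $A=k\times k$, then $y_{(\alpha_1,\alpha_2)}=y_{\alpha_1}y_{\alpha_2}$, so this case follows from the case of degree $1$. We may thus assume that $A$ is a field.

\emph{Step 1: reduction to symbols.} Induct on the product of the orders. Suppose that the order of $\alpha$ is composite, and let $p$ be a prime factor of it. By induction, $(1-y_{p\alpha})e=0$. Over each residue field of $RP_{p\alpha}$ the class $\alpha$ is killed by $p$, so $e$ vanishes over that field, again by induction. Lemma \ref{spreadlem} gives $y_{p\alpha}e=0$, and so $e=0$. The same applies to $\beta$.

We may therefore assume that $\alpha$ and $\beta$ are killed by distinct primes $p$ and $p'$. By the Merkurjev-Suslin theorem \cite[Theorem 2.5.7]{GSz}, $\alpha$ is a sum of symbols $(a,b)_p$, and likewise for $\beta$. By (\ref{ideal}), we may assume that each is a single symbol.

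\emph{Step 2: norm tori.} Let $\alpha=(a,b)_p$ and $A'=A[u]/(u^p-a)$, and let $\sigma$ generate the Galois group of this cyclic \'etale algebra. For $c\in A^\times$, let $T_c$ be the $A$-variety $N_{A'/A}(x)=c$. It is a torsor under the torus $T=T_1$. We need three facts.

First, $x\mapsto x/\sigma x$ identifies $T$ with $(R_{A'/A}\Gm)/\Gm$, an open subset of $\PP^{p-1}$. So $RT$ is rational. The same map, restricted to $T$, has kernel the scalars $\mu_p$. So $T/\mu_p\simeq T$.

Second, $T_b\simeq T_{b^\lambda}$ for $1\le\lambda\le p-1$, via $x\mapsto x\cdot\sigma x\cdots\sigma^{\lambda-1}x$. Indeed, $\ZZ[\zeta_p]$ acts on $T$ with $\zeta_p$ acting as $\sigma$, and $1+\zeta_p+\dots+\zeta_p^{\lambda-1}$ is a unit.

Third, a field splits $\alpha$ exactly when $RT_b$ has a point over it, and then $RT_b\simeq RT$ over that field. So (\ref{absorb}) and Lemma \ref{spreadlem} give
\begin{equation}\label{torsorclass}
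[RT_b]=y_\alpha[RT_b]=y_\alpha[RT].
\end{equation}

\emph{Step 3: an isogeny.} The group $G=\mu_p\times\mu_p$ acts freely on $V=T\times\on{Spec}A[v]/(v^p-b)$, with quotient $T/\mu_p\simeq T$. It has $p+1$ subgroups $H$ of order $p$. The quotients of $V$ by the two factors are isomorphic to $V$ and $T$. The other quotients are the $T_{b^\lambda}\simeq T_b$, via $(x,v)\mapsto xv^\lambda$. Decomposing by the idempotents attached to the subgroups $H$, we find
$$\ZZ[1/p][G]\oplus\ZZ[1/p]^{\oplus p}\simeq\bigoplus_H\ZZ[1/p][G/H].$$
Hence the $A$-varieties
$$Y=V\sqcup T^{\sqcup p}\qquad\text{and}\qquad Y'=V\sqcup T\sqcup T_b^{\sqcup(p-1)}$$
are $p$-isogenous. It follows that the $k$-varieties $RY$ and $RY'$ are $p$-isogenous. To see this in degree $2$, note that the sheaf attached to $RY\to RT$ is the descent to $k$ of the external tensor product of the sheaf attached to $Y\to T$ with its Galois conjugate. This construction is functorial in the sheaf.

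\emph{Step 4: conclusion.} We claim that $Z\mapsto e[RZ]$ is additive on disjoint unions. This is clear in degree $1$. In degree $2$, $R(Z_1\sqcup Z_2)$ is the disjoint union of $RZ_1$, $RZ_2$ and a variety which maps to $\on{Spec}A$. Over each residue field of the last variety, $A$ splits and so $e$ vanishes. The claim follows from Lemma \ref{spreadlem}.

Using (\ref{torsorclass}) and $ey_\alpha=0$, we get
$$e([RY]-[RY'])=(p-1)\,e\,([RT]-[RT_b])=(p-1)\,e\,[RT].$$
Carry out the same construction for $\beta$, and multiply the two identities. Since $[RT]$ and its analogue for $\beta$ are units, Lemma \ref{coprimelem} gives $(p-1)(p'-1)e=0$. By Lemma \ref{zetalem}(b), $e=0$.
\end{proof}

\section{Genus One Curves and Elliptic Surfaces}
The main result of this section is the following.

\begin{thm}[Coprime torsors]\label{torsorthm}
Let $J$ be an elliptic curve over $k$, and write $C_c$ for the torsor with class $c\in H^1(k,J)$. If $a,b\in H^1(k,J)$ have coprime orders, then
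$$[C_{a+b}]+[J]\equiv[C_a]+[C_b]\mod F^0\mcl M_k.$$
\end{thm}

The idea is to recover the class of a genus one curve from families of Severi-Brauer varieties, to which Proposition \ref{brauerprop} applies. Let $C$ be a smooth projective curve of genus one over $k$, and let $\Lambda$ be a line bundle on $C$ of degree $2n\ge4$. Define
$$\Xi=\{D\in\Sym^nC:2D\in|\Lambda|\},$$
$$W=W(\Lambda)=\{(D,D')\in(\Sym^nC)^2:D+D'\in|\Lambda|,\ D\not\sim D'\}/S_2.$$
Then $\Xi$ has dimension $n-1$, and $W$ is geometrically irreducible of dimension $2n-1$.

\begin{prop}\label{secantprop}
The variety $W$ is rational over $k$. If $n\ge3$, then
$$[C]\,\LL^{2n-3}\equiv[W]+[\Xi]\,\LL^{n-1}-[\PP^{2n-1}]\mod F^{2n-3}.$$
\end{prop}
\begin{proof}
We argue with geometric points; all the constructions are defined over $k$. Recall that in characteristic zero, a morphism which is bijective on geometric points is a piecewise isomorphism.

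Embed $C$ in $P=\PP^{2n-1}$ by $|\Lambda|$, and write $\overline D$ for the span of an effective divisor $D$. By Riemann-Roch, $\dim\overline D=\deg D-1$ for $\deg D\le2n$, except that $\overline D$ is a hyperplane when $D\in|\Lambda|$. The span of $\overline{D_1}\cup\overline{D_2}$ is $\overline{\on{lcm}(D_1,D_2)}$. So for $D_1,D_2$ of degree at most $n$,
\begin{equation}\label{meet}
\overline{D_1}\cap\overline{D_2}=\overline{\gcd(D_1,D_2)},
\end{equation}
with one exception: if $D_1,D_2$ are disjoint and $D_1+D_2\in|\Lambda|$, then the intersection is a single point.

Let $\Sec\subset P$ be the union of the spans of the divisors of degree $n-1$. It has dimension at most $2n-3$. If $\deg D=n$, then by (\ref{meet}), $\overline D\cap\Sec$ is the union of the spans of the finitely many proper subdivisors of $D$. Let
$$I=\{(D,z)\in\Sym^nC\times P:z\in\overline D\}.$$
This is the projectivization of a vector bundle of rank $n$ on $\Sym^nC$.

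\emph{The fibers of $I\to P$.} A point $z\in P$ is a linear form on $H^0(\Lambda)$, up to scalars. For a line bundle $M$ of degree $n$, it defines a pairing
$$H^0(M)\times H^0(\Lambda\otimes M^{-1})\to\bar k,\qquad(s,s')\mapsto z(ss')$$
between spaces of dimension $n$. The section $s$ is in the left kernel exactly when $z\in\overline{\on{div}s}$, and similarly on the right. So if $z\in\overline D$ with $\deg D=n$, then $z\in\overline{D'}$ for some $D'$ with $D+D'\in|\Lambda|$.

Suppose now that $z\notin\Sec$. By (\ref{meet}), any two distinct divisors in the fiber of $I$ over $z$ are disjoint, and their sum lies in $|\Lambda|$. If the fiber contains some $D\notin\Xi$, it therefore consists of exactly two divisors $D,D'$: a third would be linearly equivalent to both. In particular $I\to P$ is generically finite, and hence surjective. If instead the fiber contains some $D\in\Xi$, then it is the projectivized kernel of the pairing for $M=\mcl O(D)$, a linear subspace of $|D|$.

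Let $P'$ be the union of the $\overline D$ for $D\in\Xi$, and let $W^+\subset W$ be the dense open set of disjoint pairs. For $\{D,D'\}\in W^+$, the point $\overline D\cap\overline{D'}$ is not in $\Sec$, since by (\ref{meet}) the span of a proper subdivisor of $D$ misses $\overline{D'}$. By the description of the fibers, $\{D,D'\}\mapsto\overline D\cap\overline{D'}$ is a bijective morphism
$$W^+\to P\setminus(\Sec\cup P').$$
So $W$ is rational, and
\begin{equation}\label{one}
[P]\equiv[W^+]+[P']\mod F^{2n-3}.
\end{equation}

\emph{The class of $P'$.} The restriction $I_\Xi$ of $I$ to $\Xi$ has dimension $2n-2$ and maps onto $P'$. The preimage of $\Sec$ in $I_\Xi$ has dimension at most $2n-3$. Away from that preimage, the locus where $I_\Xi\to P'$ is not injective is the image of
$$\{(D,D')\in\Xi^2:D\sim D',\ D\cap D'=\emptyset\}\to I_\Xi,\qquad(D,D')\mapsto(D,\overline D\cap\overline{D'}).$$
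The source has dimension $2n-2$. The fibers have positive dimension, because $D'$ can be moved in the pencil spanned by $D$ and $D'$. So this locus also has dimension at most $2n-3$, and
\begin{equation}\label{two}
[P']\equiv[I_\Xi]\equiv[\Xi]\,\LL^{n-1}\mod F^{2n-3}.
\end{equation}

\emph{The class of $W\setminus W^+$.} Let $n\ge3$. Consider the family over $C$ whose fiber at $x$ is $W(\Lambda(-2x))$. Adding $x$ to both divisors maps its total space onto $W\setminus W^+$. This map is injective on the dense open set of disjoint pairs, since there $x$ is recovered as the greatest common divisor. By the first assertion of the proposition, applied over $k(C)$, the generic fiber of the family is rational of dimension $2n-3$. Hence
\begin{equation}\label{three}
[W]-[W^+]\equiv[C]\,\LL^{2n-3}\mod F^{2n-3}.
\end{equation}
Now combine (\ref{one}), (\ref{two}) and (\ref{three}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsorthm}]
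Choose $n\ge3$ such that each $C_c$, for $c\in\{0,a,b,a+b\}$, carries a line bundle $H_c$ of degree $n$. Let $W_c$ and $\Xi_c$ be the varieties attached to $\Lambda=H_c^{\otimes2}$. The map
$$\Sym^nC_c\to\on{Pic}^0(C_c)=J,\qquad D\mapsto\mcl O(D)\otimes H_c^{-1}$$
is a Severi-Brauer scheme of relative dimension $n-1$.

Let $x$ be a point of $J$ with values in a field $A$. The class $\alpha_c(x)\in\Br(A)$ of the fiber over $x$ is the obstruction to representing $x$ by a line bundle on $(C_c)_A$. Up to a universal sign, this is the Tate pairing of $c$ with $x$ \cite{Lichtenbaum}. That is, it is the image of $c$ under the connecting homomorphism $H^1(A,J)\to\Br(A)$ of the extension of $J$ by $\Gm$ defined by $x$. In particular it is additive in $c$. So $\alpha_0(x)=0$, $\alpha_{a+b}(x)=\alpha_a(x)+\alpha_b(x)$, and the last two classes have coprime orders.

The variety $W_c$ maps to $U=(J\setminus J[2])/{\pm1}$. Let $s\in U$, and let $x:\on{Spec}A\to J$ be its preimage, so that $A$ is an \'etale $k(s)$-algebra of degree $2$. The fiber of $W_c$ over $s$ is the Weil restriction to $k(s)$ of the fiber of $\Sym^nC_c$ over $x$. Its class is $y_{\alpha_c(x)}[R\PP^{n-1}]$. By Proposition \ref{brauerprop} and Lemma \ref{spreadlem},
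$$[W_{a+b}]+[W_0]=[W_a]+[W_b]\quad\text{in }\hat K_k.$$
The variety $\Xi_c$ is the restriction of $\Sym^nC_c$ to $J[2]$. So the same identity holds for the $\Xi_c$, by Proposition \ref{brauerprop} in degree $1$. Proposition \ref{secantprop} now gives
$$([C_{a+b}]+[J]-[C_a]-[C_b])\,\LL^{2n-3}\in F^{2n-3}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{dolgthm}]
We use the following standard facts \cite[Chapter V]{CD}. The Jacobian $X_0\to\PP^1$ of $X$ is a rational elliptic surface; let $J$ be its generic fiber, over $k=\CC(\PP^1)$. The relatively minimal model of any $J$-torsor has $\chi(\mcl O)=1$. The multiplicity of its fiber over a point is the order of the class of the torsor over the corresponding local field. Finally, the Tate-Shafarevich group of $J$ is $\Br(X_0)=0$, so a torsor is determined by its local classes.

Let $m_1,\dots,m_r$ be the multiplicities of $X$, and let $a\in H^1(k,J)$ be its class. Since the $m_i$ are pairwise coprime, $a$ has order $m_1\cdots m_r$. Write $a=a_1+\dots+a_r$, where $a_i$ is a multiple of $a$ of order $m_i$. The relatively minimal model $X_i$ of $C_{a_i}$ has just one multiple fiber $m_iD_i$. The canonical bundle formula gives $K_{X_i}\sim-D_i$. So $X_i$ has $q=P_2=0$, and it is rational by Castelnuovo's criterion.

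Applying Theorem \ref{torsorthm} repeatedly, we get
$$[C_a]-[J]\equiv\sum_i([C_{a_i}]-[J])\mod F^0\mcl M_k.$$
All closed fibers of our surfaces are curves. So Lemma \ref{spreadlem} gives
$$[X]-[X_0]\equiv\sum_i([X_i]-[X_0])\mod F^1\mcl M_\CC.$$
Each of $X_0,\dots,X_r$ is rational, so $[X]\equiv\LL^2\bmod F^1$. By Lemma \ref{zetalem}(a), MSSP holds for $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By the classification of surfaces, a surface with $p_g=q=0$ which is not of general type is either rational or a blow-up of a relatively minimal elliptic surface over $\PP^1$ with Euler number $12$. In the second case,
$$H_1(X,\ZZ)=\Big(\bigoplus_i\ZZ/m_i\Big)\Big/(1,\dots,1),$$
where the $m_i$ are the multiplicities \cite[Chapter II, \S2]{FM}. This group vanishes exactly when the $m_i$ are pairwise coprime.

Assume (ii). The hypotheses of the theorem and condition (ii) are deformation invariant. So (i) follows from Theorem \ref{dolgthm} and Lemma \ref{zetalem}(a).

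Assume (i). Then $p_g=0$ by Theorem \ref{formsthm}. If $H_1(X,\ZZ)\ne0$, then $X$ is elliptic and two of its multiplicities have a common prime factor. Relatively minimal elliptic surfaces over $\PP^1$ with the same positive Euler number and the same multiplicities are deformation equivalent \cite[Chapter I, Theorem 7.6]{FM}. So $X$ is deformation equivalent to a blow-up of a surface from Corollary \ref{torsioncor}, contradicting (i).
\end{proof}

\begin{rem}[Kodaira dimension zero]\label{biellipticrem}
Theorem \ref{torsorthm} also applies to some irregular surfaces. Let $E=\CC/\ZZ[\sqrt{-2}]$, and let $E_0$ be the elliptic curve with $j=0$. Let $\ZZ/6$ act faithfully on $E_0$ fixing the origin, and on $E$ by translations through the kernel of $\sqrt{-2}\,(1+\sqrt{-2})$. The quotient $X=(E_0\times E)/(\ZZ/6)$ is a bielliptic surface. Over $E_0/(\ZZ/6)=\PP^1$ it has Jacobian $\PP^1\times E$. The $2$-primary and $3$-primary parts of its class give surfaces ruled over $E/(\ZZ/2)\simeq E$ and $E/(\ZZ/3)\simeq E$. As above, we get $\nm X\equiv\nm E\bmod F^{-1}$. MSSP holds for curves, so it holds for $X$.
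\end{rem}

Our results do not classify all surfaces satisfying MSSP. Theorem \ref{formsthm} settles the case $p_g>0$, and ruled surfaces satisfy MSSP by Lemma \ref{zetalem}(a). When $p_g=0$, we have no general result for surfaces of general type or for irregular non-ruled surfaces. Moreover, Theorem \ref{dualthm} needs a degeneration, so we do not know whether MSSP fails for \emph{every} Enriques surface. The evidence above suggests the following.

\begin{question}
Does MSSP hold for every smooth projective complex surface with $p_g=0$ and torsion-free integral cohomology? In particular, does it hold for the Barlow surface?
\end{question}

\end{document}
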